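\documentclass[11pt,a4paper]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{condition}[theorem]{Condition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\def\P{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cross}{\mathrm{Cross}}
\newcommand{\two}{\mathrm{Two}}
\newcommand{\dd}{\mathsf{d}}

\begin{document}

\title[The correlation length exponent of shot noise fields]{The correlation length exponent of planar shot noise fields with heavy-tailed marks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
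We compute the correlation length exponent for the excursion sets of a family of planar symmetric shot noise fields. Let the kernel decay like $|x|^{-\alpha}$, $\alpha>2$, let the marks have tail index $\gamma$, and suppose that $H=\alpha-2/\gamma$ is positive and small. We prove that, at distance $\ell$ above the critical level, a rectangle of size $R$ fails to be crossed with probability comparable to $(1+\ell R^H)^{-\gamma}$. Hence $\nu=1/H$, so these fields fall into a continuum of universality classes, all different from that of Bernoulli percolation. The method also proves the Weinrib--Halperin prediction $\nu=2/a$ for a class of smooth planar Gaussian fields with covariance decaying like $|x|^{-a}$, when $a$ is small.
\end{abstract}

\maketitle

{\bf Keywords:} Percolation, shot noise fields, critical exponents, Harris criterion

{\bf AMS:} 60G60, 60K35, 82B43

\section{Introduction}

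Take a Poisson point process $\mathcal P$ of unit intensity in the plane, give its points independent marks $Y_i$ with a symmetric density $\mu$, and fix a kernel $g$. These data define the \emph{symmetric shot noise field}
\begin{equation}\label{e:f}
f(x)=\sum_{i\in\mathcal P}Y_i\,g(x-i).
\end{equation}
Lachi\`eze-Rey and Muirhead \cite{LM} proved that the excursion set $\{f+\ell\ge0\}$ percolates exactly when $\ell>0$, for log-concave $\mu$ and regular positive kernels decaying faster than $|x|^{-3}$. They asked how far this picture extends, and Beliaev \cite[Question 6.7]{Bel} asked whether the sets at level zero behave like critical Bernoulli percolation.

\smallskip
This paper concerns the nature of the transition. Let $\cross_\ell(R_1,R_2)$ be the event that a path in $\{f+\ell\ge0\}$ crosses $[0,R_1]\times[0,R_2]$ from left to right. Squares are crossed with probability $1/2$ at level zero. Given $\eps\in(0,1/2)$, the \emph{correlation length} at level $\ell>0$ is
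\[ \xi(\ell)=\sup\{R\ge1:\ \P(\cross_\ell(R,R))\le1-\eps\}, \]
and the exponent $\nu$ is defined by $\xi(\ell)=\ell^{-\nu+o(1)}$ as $\ell\downarrow0$. For site percolation on the triangular lattice $\nu=4/3$ \cite{Kes,SW}.

\smallskip
Weinrib and Halperin \cite{WH,W} predicted that long-range correlations change this value. If the fluctuations of the medium on scale $R$ act as a shift of the level of order $R^{-H}$, they compete with the Bernoulli window $R^{-3/4}$, and one expects
\begin{equation}\label{e:WH}
\nu=\max\{4/3,\,1/H\}.
\end{equation}
For a Gaussian field with covariance $|x|^{-a}$ we have $H=a/2$. For a shot noise field with kernel $|x|^{-\alpha}$ and marks of tail index $\gamma<2$, the largest mark near a box of size $R$ has order $R^{2/\gamma}$, so that
\[ H=\alpha-2/\gamma . \]
The inequality $\nu\ge1/H$ is elementary. We prove the matching upper bound, and hence \eqref{e:WH}, for all sufficiently small $H>0$.

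\subsection{The correlation length of shot noise fields}
Our assumptions depend on a parameter $A\ge3$.

\begin{condition}\label{c:1}$\,$
\begin{itemize}
\item (Kernel) The function $g\in C^2(\R^2)$ is invariant under the symmetries of the square. For some $\alpha\in(2,A]$, all $x$ and all multi-indices with $|k|\le2$,
\[ g(x)\ge A^{-1}(1+|x|)^{-\alpha},\qquad |\partial^kg(x)|\le A(1+|x|)^{-\alpha-|k|}. \]
\item (Mark) The density $\mu$ is symmetric, and $A^{-1}\le(1+|u|)^{1+\gamma}\mu(u)\le A$ for some $\gamma>2/\alpha$ and all $u$.
\end{itemize}
\end{condition}

The inequality $\gamma>2/\alpha$ says that $H>0$. It ensures that \eqref{e:f} converges absolutely and locally uniformly.

\begin{theorem}\label{t:main}
For every $A$ there is $H_0>0$ with the following property. Suppose that Condition \ref{c:1} holds and $H<H_0$. Then for each $\rho\ge1$ there are $c,C>0$ such that, for all $R\ge1$ and $\ell\ge0$,
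\begin{equation}\label{e:main}
c\,(1+\ell R^H)^{-\gamma}\le1-\P(\cross_\ell(\rho R,R))\le C\,(1+\ell R^H)^{-\gamma}.
\end{equation}
Moreover, for each $\eps\in(0,1/2)$, $\xi(\ell)\asymp\ell^{-1/H}$ as $\ell\downarrow0$. In particular
\[ \nu=\frac{\gamma}{\alpha\gamma-2}. \]
\end{theorem}

\begin{example}
Let $g(x)=(1+|x|^2)^{-\alpha/2}$, the polynomial kernel of \cite{LM}. With Cauchy marks, $\nu=1/(\alpha-2)$ for all $\alpha>2$ close enough to $2$. With $\mu(u)=\frac\gamma2(1+|u|)^{-1-\gamma}$, a single value of $A$ serves for all $\alpha\in(2,3]$ and $\gamma\in(2/\alpha,2)$. The theorem therefore covers an open set of pairs $(\alpha,\gamma)$ for which the kernel is integrable and the marks have finite mean.
\end{example}

Write $\theta(\ell)$ for the probability that the origin lies in an unbounded component of $\{f+\ell\ge0\}$.

\begin{corollary}\label{c:main}
Under the assumptions of Theorem \ref{t:main} there are $c,C>0$ such that:
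\begin{enumerate}
\item Almost surely $\{f+\ell\ge0\}$ has no unbounded component if $\ell\le0$, and exactly one if $\ell>0$.
\item $c\,\ell^\gamma\le\theta(\ell)\le C\ell^{c}$ for $\ell\in(0,1]$.
\item $\P(\cross_0(\rho R,R))\ge c\,\rho^{-1-\gamma H}$ for all $\rho,R\ge1$.
\end{enumerate}
\end{corollary}

Cardy's formula decays exponentially in $\rho$, so by (3) it fails for these fields.

\subsection{The correlation length of Gaussian fields}
Let $q\ge0$ be a non-zero smooth radial function supported in the unit disc, let $\mathcal W$ be white noise on $\R^2\times[1,\infty)$, and for $a>0$ put
\begin{equation}\label{e:F}
F(x)=\int t^{-(a+3)/2}\,q\Big(\frac{x-y}{t}\Big)\,\mathcal W(dy,dt).
\end{equation}
This is a smooth isotropic Gaussian field, whose covariance is a positive multiple of $|x|^{-a}$ for $|x|\ge2$.

\begin{theorem}\label{t:gauss}
There is $a_0=a_0(q)>0$ such that, for every $a\in(0,a_0)$ and $\eps\in(0,1/2)$, the correlation length of $F$ satisfies $\xi(\ell)\asymp\ell^{-2/a}$ as $\ell\downarrow0$.
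\end{theorem}

\subsection{Relationship to previous work}
The relation $\nu=2/a$ was proved by Drewitz, Pr\'evost and Rodriguez \cite{DPR} for the Gaussian free field on the cable systems of certain transient graphs. That model has an integrable structure which is absent here. For smooth Gaussian fields, Muirhead and Vanneuville \cite{MV} bounded the near-critical window polynomially when $a>2$. For strongly correlated fields, Muirhead \cite{M} proved sharpness and box-crossing estimates, and Muirhead and Severo \cite{MS} found the decay of connection probabilities at a fixed subcritical level. Tightness of crossing heights for the planar discrete free field, formally the case $H=0$, is the subject of \cite{FX}. On the short-range side, recent preprints \cite{O1,O2} obtain Cardy's formula and the pivotal exponent $3/4$ for Voronoi percolation. We do not use these results. We know of no earlier determination of $\nu$ for a shot noise field, or for a smooth Gaussian field with non-integrable correlations.

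\smallskip
Our proof combines several existing ideas. The OSSS inequality \cite{OSSS} was used for shot noise fields in \cite{LM}, together with a comparison between resampling a mark and varying it; for its Poisson version see \cite{LPY}. Applying it to all scales of a field at once is the idea of \cite{M}. Differentiating the crossing threshold at a saddle point comes from \cite{Riv,MRV}, exploring an interface to reduce revealment from \cite{SS}, and our box-crossing estimates from \cite{KT}.

\smallskip
The gain comes from the following observation. By OSSS, the noise on scale $r$ should contribute at most $r^{-H}\delta(r,R)$ to the near-critical window on scale $R$, where $\delta$ is the revealment. The sum over dyadic $r$ has order $R^{-H}$ if $\delta$ decays with an exponent larger than $H$. Exploring clusters does not achieve this, since in our setting the one-arm exponent is at most $\gamma H$. A level line, however, is obstructed by a circuit of \emph{either} sign. We use this to bound the two-arm exponent from below uniformly as $H\to0$.

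\smallskip
Heavy tails add a second difficulty: a mark has a small core in which it exceeds its nominal amplitude by an arbitrarily large factor. We show that a saddle point in a core essentially forces a comparable mark of the opposite sign to be nearby. The influence of such a pair is then bounded by the influences of its two members taken separately.

\subsection{Optimality of the assumptions}
The restriction to small $H$ is a limitation of the proof. The constants $H_0$ and $a_0$ derive from box-crossing bounds and are far below the predicted values $3/4$ and $3/2$.

\begin{question}
Does $\nu=1/H$ hold for every $H<3/4$? Does it hold for small $H$ in dimensions $d\ge3$, with $H=\alpha-d/\gamma$?
\end{question}

\subsection{Outline of the rest of the paper}
Section \ref{s:prelim} contains preliminaries and Section \ref{s:arm} the arm estimates. In Section \ref{s:window} we prove that the near-critical window has order at most $R^{-H}$. Theorem \ref{t:main} and Corollary \ref{c:main} are deduced in Section \ref{s:main}, and Theorem \ref{t:gauss} is proved in Section \ref{s:gauss}. Appendix \ref{s:app} gives the concentration inequalities used throughout.

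\section{Preliminary results}\label{s:prelim}

Until Section \ref{s:gauss} we assume Condition \ref{c:1} and $H\le1/4$, so that $2/A<\gamma<8/7$. Constants $c,C>0$ may depend on $g$ and $\mu$. We call a constant \emph{uniform} if it depends only on $A$. Closed balls are written $B(y,s)$, and $B(s)=B(0,s)$.

\subsection{The marked point process}
Let $\eta$ be the Poisson process of marked points $m=(y,u)$. Its intensity is $dm=\mu(u)\,dy\,du$, and $|E|$ denotes the measure of a set $E$ of marked points. With $g_y=g(\cdot-y)$ we have $f=\sum_{m\in\eta}ug_y$. The \emph{scale} of $m$ is
\[ r(m)=(1+|u|)^{\gamma/2}. \]
For every $r>0$, the points of scale at least $r$ have spatial intensity at most $Cr^{-2}$. A large mark of scale $r$ has amplitude of order $r^{2/\gamma}s^{-\alpha}=r^{-H}(r/s)^\alpha$ at distance $s\ge1$.

\smallskip
Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Given a \emph{range} $\dd(m)\in[0,\infty]$ depending only on $|u|$, put
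\[ f^\dd(x)=\sum_{m\in\eta}u\,g_y(x)\,\chi\big(|x-y|/\dd(m)\big), \]
omitting the terms with $\dd(m)=0$. For $|k|\le2$, the $k$-th derivative of a term is at most $C|u||x-y|^{-\alpha-|k|}$ in absolute value, with $C$ uniform. Each such field increases when a positive point is added or a negative point is removed. It is therefore positively associated by the Harris--FKG inequality. For this and for the Mecke formula see \cite{LP}.

\begin{lemma}[Adding a point]\label{l:add}
Let $0<|E|<\infty$. If $\eta+\delta_m\in\mathcal E'$ whenever $\eta\in\mathcal E$ and $m\in E$, then $\P(\mathcal E')\ge\P(\mathcal E)^2|E|/(1+|E|)$.
\end{lemma}
\begin{proof}
The Mecke formula gives $\E[\eta(E)\id_{\mathcal E'}]\ge|E|\P(\mathcal E)$. Apply the Cauchy--Schwarz inequality with $\E[\eta(E)^2]=|E|+|E|^2$.
\end{proof}

For $s\ge1$ and $a\ge s^{-H}$ we shall take
\[ E(s,a)=\{s\le|y|\le2s,\ C_1as^\alpha\le u\le2C_1as^\alpha\}. \]
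If the uniform constant $C_1$ is large enough then, for $m\in E(s,a)$,
\begin{equation}\label{e:E}
ug_y\ge a\text{ on }B(5s),\qquad 14s\le r(m)\le C(as^H)^{\gamma/2}s,\qquad |E(s,a)|\asymp(as^H)^{-\gamma},
\end{equation}
all constants being uniform.

\subsection{Crossing thresholds}
Let $\phi$ be continuous on a rectangle $Q$. Define $T_Q(\phi)$ as the largest $t$ for which $\{\phi\ge t\}\cap Q$ contains a continuum (a compact connected set) joining the left and right sides. By planar duality it is also the smallest $t$ for which $\{\phi\le t\}\cap Q$ contains a continuum joining top and bottom. The map $T_Q$ is increasing and $1$-Lipschitz in the supremum norm. Also $T_Q(\phi)>t$ if and only if a path in $\{\phi>t\}$ joins the left and right sides. We abbreviate
\[ T_R=T_{[0,3R]\times[0,R]}(f). \]
Since $g>0$, conditioning on everything except one mark shows that $T_Q(f)$ has no atoms. So a crossing at level $\ell$ is the event $\{T_Q(f)\ge-\ell\}$, up to a null set.

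\smallskip
The annulus $\mathcal A(x,s)=x+\big([-3s,3s]^2\setminus(-s,s)^2\big)$ is the union of four $6s\times2s$ rectangles. Its \emph{barrier} $\beta_{x,s}(\phi)$ is the least of the four thresholds for crossing these rectangles lengthwise. A path across the annulus crosses one of the rectangles widthwise. Approximating continua by paths, we obtain:
\begin{equation}\label{e:barrier}
\text{every continuum crossing $\mathcal A(x,s)$ contains a point of $\mathcal A(x,s)$ where $\phi\ge\beta_{x,s}(\phi)$.}
\end{equation}

\begin{lemma}[Box-crossing estimates]\label{l:rsw}
Let $\phi$ be a continuous, stationary, positively associated field whose law is invariant under the symmetries of the square and under $\phi\mapsto-\phi$. Then $\P(T_Q(\phi)\ge0)\ge1/2$ if $Q$ is a square. For a $\rho R\times R$ rectangle this probability is at least a constant $c(\rho)>0$ depending only on $\rho$. Moreover $\P(\beta_{x,s}(\phi)\ge0)$ is at least an absolute positive constant.
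\end{lemma}
\begin{proof}
The first claim follows from duality and symmetry. By \cite[Theorem 1]{KT}, for each $\rho\ge1$ there is an increasing homeomorphism $\psi_\rho$ of $[0,1]$ with the following property. For any positively associated bond percolation invariant under the symmetries of $\Z^2$, if a rectangle of aspect ratio $\rho$ is crossed widthwise with probability $p$, then it is crossed lengthwise with probability at least $\psi_\rho(p)$. Apply this on a fine square lattice, opening the edges along which $\phi\ge-\delta$. Let the mesh tend to zero, and then let $\delta\downarrow0$. The last claim follows by association.
\end{proof}

The next lemma locates the derivative of the threshold without any assumption on critical points.

\begin{lemma}[Saddle points]\label{l:saddle}
Let $\phi,h_1,\dots,h_n$ be continuous on $Q$, let $T=T_Q(\phi)$, and suppose that $t\mapsto T_Q(\phi+\sum_i t_ih_i)$ is differentiable at $0\in\R^n$. Let $\mathcal S$ be the set of points lying both on a left--right continuum in $\{\phi\ge T\}\cap Q$ and on a top--bottom continuum in $\{\phi\le T\}\cap Q$. Then there is a probability measure $\pi$ on $\mathcal S$ such that $\partial_iT=\int h_i\,d\pi$ for all $i$.
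\end{lemma}
\begin{proof}
Fix a top--bottom continuum $\Gamma$ in $\{\phi\le T\}$, and let $h=\sum_i c_ih_i$. For $t>0$ choose a left--right continuum $\Gamma_t$ on which $\phi+th\ge T_Q(\phi+th)$, and a point $z_t\in\Gamma\cap\Gamma_t$. Then $T_Q(\phi+th)\le T+th(z_t)$. Along a sequence $t\downarrow0$ the sets $\Gamma_t$ converge in the Hausdorff metric and $z_t$ converges to a point of $\mathcal S$. Hence $\sum_i c_i\partial_iT\le\max_{\mathcal S}h$ for every $c\in\R^n$. Since $\mathcal S$ is compact, the gradient lies in the convex hull of $\{(h_i(z))_i:z\in\mathcal S\}$.
\end{proof}

\section{Arm estimates}\label{s:arm}

Let $\two_\ell(s,S)$ be the event that each of $\{\phi\ge\ell\}$ and $\{\phi\le\ell\}$ contains a continuum joining $B(s)$ to $\partial B(S)$. The essential feature of the next result is that its exponent does not degenerate as $H\to0$.

\begin{proposition}[Two arms]\label{p:two}
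There are uniform constants $c_0\in(0,1)$ and $C_0$ such that
\[ \P\big(f^\dd\in\two_\ell(s,S)\big)\le C_0(s/S)^{c_0},\qquad 1\le s\le S, \]
in each of the following cases:
\begin{enumerate}
\item $\dd(m)\ge r(m)$ whenever $r(m)<S$, and $\ell\in\R$;
\item $\dd(m)\le s$ for all $m$, and $\ell\ne0$.
\end{enumerate}
\end{proposition}

\begin{proof}
In case (2) the restrictions of the field to the annuli $\mathcal A(0,5^is)$, $i\ge0$, are independent. By Lemma \ref{l:rsw} and \eqref{e:barrier}, each annulus blocks one of the two arms with probability bounded below.

For case (1), all constants in the proof are uniform. Let $M\ge100$ be large, to be fixed below, and let $n$ be the largest integer with $sM^{2n}\le S$. We may assume $n\ge1$. For $1\le k\le n$ put $s_k=sM^{2k-1}$, and divide the plane into the shells
\[ Z_0=\{|y|<s\},\qquad Z_k=\{s_k/M\le|y|<s_kM\},\qquad Z_{n+1}=\{|y|\ge s_nM\}. \]
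Let $\phi_j$ be the contribution to $f^\dd$ of the points in $Z_j$. These fields are independent.

\smallskip
\noindent\textbf{Step 1: each shell can build a barrier.} We claim that
\begin{equation}\label{e:build}
\P\big(\beta_{0,s_k}(\phi_k)\ge3s_k^{-H}\big)\ge c,
\end{equation}
with $c$ independent of $M$. Write $\phi_k=\phi'+\phi''$, where $\phi'$ is obtained by multiplying each term by $\chi(2|x-y|/s_k)$. On $\mathcal A(0,s_k)$, the field $\phi'$ agrees with the stationary field in which all points of $\eta$ are treated in this way. So $\beta_{0,s_k}(\phi')\ge0$ with probability bounded below.

For $\phi''-\phi''(0)$ on the square $[-3s_k,3s_k]^2$, the bound \eqref{e:tail} applies with $h(y)=Cs_k(s_k+|y|)^{-\alpha-1}$. As $\alpha\gamma+\gamma-2\ge\gamma$, we have $\int h^\gamma\le Cs_k^{-\gamma H}$. Hence, for some constant $L\ge1$, $|\phi''-\phi''(0)|\le Ls_k^{-H}$ on this square with probability at least $3/4$. Since $\phi''(0)$ is symmetric, $\phi''\ge-Ls_k^{-H}$ there with probability at least $1/4$. By the Harris--FKG inequality,
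\[ \P\big(\beta_{0,s_k}(\phi_k)\ge-Ls_k^{-H}\big)\ge c. \]
Now apply Lemma \ref{l:add} with $E=E(s_k,(L+3)s_k^{-H})$. If $M$ is large, \eqref{e:E} shows that these points have scale in $[14s_k,S)$, so their kernels are not truncated on the annulus. This proves \eqref{e:build}.

\smallskip
\noindent\textbf{Step 2: the other shells add almost a constant.} Define
\[ X_{j,k}=\sup_{\mathcal A(0,s_k)}|\phi_j-\phi_j(0)|\quad(j>k),\qquad X_{j,k}=\sup_{\mathcal A(0,s_k)}|\phi_j|\quad(j<k), \]
and put $i=|j-k|$. Apply \eqref{e:tail} on the eight squares making up the annulus, with
\[ h(y)=Cs_k|y|^{-\alpha-1}\id_{\{|y|\ge s_kM^{2i-1}\}}\quad(j>k),\qquad h(y)=Cs_k^{-\alpha}\id_{\{|y|<s_kM^{1-2i}\}}\quad(j<k). \]
In both cases $\int h^\gamma\le Cs_k^{-\gamma H}M^{-\gamma i}$. Therefore
\begin{equation}\label{e:spoil}
\P\big(X_{j,k}>2^{-i}s_k^{-H}\big)\le C(4M^{-\gamma})^i.
\end{equation}
Say that $j$ \emph{spoils} $k$ when this event occurs. Let $L_j$ be the largest distance from $j$ to an index that it spoils, or $0$ if there is none. The $L_j$ are independent, and $\E e^{4L_j}\to1$ as $M\to\infty$, uniformly in $j$. At most $2\sum_jL_j$ indices are spoiled.

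\smallskip
\noindent\textbf{Step 3: choosing the sign.} Reveal the shells from the outside in. Let $\varsigma_k=1$ if $\sum_{j>k}\phi_j(0)\ge\ell$, and $\varsigma_k=-1$ otherwise. Let $G_k$ be the indicator of $\{\beta_{0,s_k}(\varsigma_k\phi_k)\ge3s_k^{-H}\}$. By \eqref{e:build} and symmetry, $G_k=1$ with conditional probability at least $c$ given the shells $j>k$.

If $G_k=1$ and $k$ is not spoiled, the errors add up to at most $2s_k^{-H}$, and so
\[ \beta_{0,s_k}\big(\varsigma_k(f^\dd-\ell)\big)\ge s_k^{-H}>0. \]
By \eqref{e:barrier} this excludes one of the arms. The two-arm event thus implies $\sum_kG_k\le2\sum_jL_j$, which has probability at most
\[ \big(\E e^{4\sum L_j}\big)^{1/2}\big(\E e^{-2\sum G_k}\big)^{1/2}\le\big(\max_j\E e^{4L_j}\big)^{(n+2)/2}(1-c/2)^{n/2}. \]
For a large uniform $M$ this decays exponentially in $n$.
\end{proof}

\begin{proposition}[One arm]\label{p:one}
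There are $c,C>0$, depending on $H$, such that for $1\le s\le S$ and $\ell\le S^{-H}$, the set $\{f+\ell\ge0\}$ connects $B(s)$ to $\partial B(S)$ with probability at most $C(s/S)^c$.
\end{proposition}
\begin{proof}
Repeat the proof of case (1) with $\varsigma_k=-1$, and with $X_{j,k}=\sup_{\mathcal A(0,s_k)}|\phi_j|$ also for $j>k$. For $j>k$ now take $h(y)=C|y|^{-\alpha}\id_{\{|y|\ge s_kM^{2i-1}\}}$. This gives \eqref{e:spoil} with $M^{-\gamma H}$ in place of $M^{-\gamma}$ and with $C$ depending on $H$. Choose $M$ depending on $H$.
\end{proof}

\section{The near-critical window}\label{s:window}

Let $\eps_0>0$ be a small absolute constant, chosen in the proof of Lemma \ref{l:jump}. Say that $W\ge1$ is \emph{admissible up to $R$} if
\[ \P(T_s<-Ws^{-H})\le\eps_0\qquad\text{for all }s\in(0,R]. \]
Define the uniform constants
\[ \kappa=\frac{c_0}{64},\quad B_0=5+\frac3{c_0},\quad B_1=A(B_0+2),\quad B_2=1+\frac{2+4B_1}{\kappa},\quad H_0=\frac1{2B_2}\le\frac\kappa4. \]

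\begin{theorem}\label{t:window}
If $H<H_0$, there is a $W<\infty$ that is admissible up to every $R$.
\end{theorem}

We shall show that any sufficiently large admissible constant can be halved. In this section no constant depends on $W$, on $R$, or on the parameter $K$ introduced below.

\subsection{Large deviations need a large mark}
The first step is to show that, outside the window, many small marks are very unlikely to act together to create a long path of the wrong sign.

\begin{lemma}\label{l:jump}
Let $W$ be admissible up to $s$. Let $M\ge1$, $a\ge MWs^{-H}$, $y\in\R^2$ and $\bar r\in[s,\infty]$. Call $m'=(y',u')$ \emph{heavy} if
\[ |u'|(s+|y'-y|)^{-\alpha}>a/M, \]
and let $\phi$ be the sum of $u'g_{y'}$ over the non-heavy points of $\eta$ with $r(m')<\bar r$. Then, for every $p$,
\[ \P\big(\{\phi\le-a\}\cap B(y,10s)\text{ contains a continuum of diameter at least }s/10\big)\le C_pM^{-p}. \]
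\end{lemma}

\begin{proof}
We may assume that $M$ is large. Put $n=M^{1/(2\alpha)}$ and $s_0=s/n$, so that $Ws_0^{-H}\le aM^{-1/2}$. For $v\in s_0\Z^2\cap B(y,12s)$ let $D_v=v+[-3s_0,3s_0]^2$. Write $\phi=\phi_v+\phi^v$, where $\phi_v$ collects the points within distance $10s_0$ of $v$. Decompose $f=f_v+f^v$ in the same way.

A point contributing to $\phi^v$ satisfies $s+|y'-y|\le Cn|y'-v|$. So Lemma \ref{l:conc} applies on $D_v$ with
\[ b(m')=C\min\{aM^{-1/2},\,|u'||y'-v|^{-\alpha}\}\id_{\{|y'-v|>10s_0\}}. \]
By \eqref{e:int}, $\|b\|_2^2\le C(aM^{-1/2})^{2-\gamma}s_0^{-\gamma H}\le Ca^2/M$. By \eqref{e:mom} and a union bound, outside an event of probability $C_pM^{-p}$ we have
\begin{equation}\label{e:far}
\sup_{D_v}|\phi^v|\le a/4\qquad\text{for all }v.
\end{equation}

Call $v$ \emph{bad} if $\beta_{v,s_0}(\phi_v)<-a/2$. Every point omitted from $\phi$ has scale at least $s$, so $\P(\phi_v\ne f_v)\le Cn^{-2}$. By \eqref{e:tail}, $\P(\sup_{D_v}|f^v|>a/4)\le CM^{-\gamma/2}$. By admissibility, $\P(\beta_{v,s_0}(f)<-a/4)\le4\eps_0$. Hence each $v$ is bad with probability at most $5\eps_0$. These events are mutually independent for vertices more than $20s_0$ apart.

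Suppose that \eqref{e:far} holds and that the continuum in the statement exists. By \eqref{e:barrier}, every $v$ for which it meets $v+[-s_0,s_0]^2$ is bad. There is then a self-avoiding lattice path of at least $n/20$ bad vertices. For a small absolute $\eps_0$, the Peierls argument bounds the probability of such a path by $Cn^22^{-n/20}$.
\end{proof}

\subsection{Three estimates}
Assume $H<H_0$, and let $W$ be admissible up to $R$. Let $K$ be sufficiently large, and suppose that
\begin{equation}\label{e:K}
R/K\text{ is a power of }2,\qquad K^{B_0}\le R,\qquad W\le K^{2B_1}.
\end{equation}
Set
\[ w=WR^{-H}/8,\qquad Q_0=[0,3R]\times[0,R],\qquad Q=[0,6R]\times[0,R],\qquad\Lambda=[-10R,10R]^2. \]
Let $\bar f$ be the contribution to $f$ of the points of scale less than $R/K$, and let $\mathcal M$ be the set of such marked points located in $\Lambda$. For dyadic $r\in[1,R/K)$, a point has \emph{class} $r$ if $r\le r(m)<2r$. Its mark then satisfies $|u|<u_r:=(2r)^{2/\gamma}-1$. Sums over $r$ always run over these classes.

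\smallskip
Let $\tau(\phi)=\max\{-w,\min\{w,T_Q(\phi)\}\}$, and define the weighted influence $J=\sum_rJ_r$ by
\[ J_r=\Big(\frac rR\Big)^{\kappa}r^{-2}\int_\Lambda\Delta(y,r)\,dy,\qquad\Delta(y,r)=\E\big[\tau(\bar f+u_rg_y)-\tau(\bar f-u_rg_y)\big]. \]
Note that $J$ is finite and that $\Delta(y,r)$ is non-negative and increasing in $r$.

\begin{proposition}\label{p:osss}
$\P(T_{Q_0}(\bar f)\le-2w)\le C(R^{-H}+J)/w$.
\end{proposition}

\begin{proposition}\label{p:inf}
$J\le CK^{-c}w$.
\end{proposition}

\begin{proposition}\label{p:large}
$\P(T_R<-2w-CK^{B_1}R^{-H})\le\P(T_{Q_0}(\bar f)\le-2w)+C/K$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t:window}]
By \eqref{e:tail}, $\P(\sup_{[0,1]^2}|f|>t)\le Ct^{-\gamma}$. A union bound shows that $C(1+R)^\alpha$ is admissible up to $R$, for a suitable $C$.

Fix $R_0$, and let $W$ be the least constant admissible up to $R_0$. We claim that if $W$ exceeds a constant independent of $R_0$, then $W/2$ is admissible up to $R_0$. This contradicts minimality and so proves the theorem.

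Let $R\le R_0$ and $K_*=W^{1/(2B_1)}$. If $R\le(2K_*)^{B_0}$, then $C(1+R)^\alpha\le C'W^{1/2}\le W/2$, and the required bound holds on scale $R$. Otherwise choose $K\in[K_*,2K_*)$ satisfying \eqref{e:K}. The three propositions give
\[ \P\big(T_R<-(W/4+CW^{1/2})R^{-H}\big)\le C/W+CK_*^{-c}. \]
For large $W$ this implies $\P(T_R<-\frac12WR^{-H})\le\eps_0$.
\end{proof}

\subsection{Exploring the level set}
We use the two-function form of the OSSS inequality \cite[Section 3]{OSSS}. Let $X,X'$ be $\{0,1\}$-valued functions of finitely many independent variables. Suppose a randomised algorithm determines $X$, and queries the variable $b$ with probability $\delta_b$. Then
\begin{equation}\label{e:osss}
\mathrm{Cov}(X,X')\le\frac12\sum_b\delta_b\,\E|X'-X'^{(b)}|,
\end{equation}
where the superscript indicates that $b$ has been resampled.

\begin{proof}[Proof of Proposition \ref{p:osss}]
\textbf{Step 1: truncation.} Let $\tilde f=f^\dd$, where $\dd(m)=R^{3/4}r(m)^{1/4}$ if $r(m)<R/K$, and $\dd(m)=0$ otherwise. Put $d_r=R^{3/4}r^{1/4}$. On a square $D$ of side $d_r$, apply \eqref{e:mom} to the class $r$ part of $\bar f-\tilde f$, with $b(m)=C|u|(d_r+\mathrm{dist}(y,D))^{-\alpha}$ on that class. Since $\alpha>2$,
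\[ \|b\|_2\le Cr^{-H}(r/d_r)^{\alpha-1}\le Cr^{-H}(r/R)^{3/4}. \]
As $C(R/r)^{1/2}$ such squares cover $Q$, we get
\begin{equation}\label{e:trunc}
\E\sup_Q|\bar f-\tilde f|\le C\sum_rR^{-H}(r/R)^{1/2-H}\le CR^{-H}.
\end{equation}

\smallskip
\noindent\textbf{Step 2: the algorithm.} Let $I_\ell(\phi)$ be the indicator that $\{\phi=\ell\}\cap Q$ contains a continuum joining top and bottom. If there is none, some left--right path avoids $\{\phi=\ell\}$, and $\phi-\ell$ has constant sign on it. It follows that
\begin{equation}\label{e:I}
I_\ell(\phi)=\id\{T_Q(\phi)\le\ell\le-T_Q(-\phi)\}.
\end{equation}
Partition $\mathcal M$ into blocks, each consisting of the points of one class $r$ in a square of side comparable to $d_r$. Our variables are the restrictions of $\eta$ to the blocks, together with its restriction to the complement of $\mathcal M$, which is never queried.

Tile $Q$ by closed square cells of side at most $1$. To reveal a cell is to query all blocks that can affect $\tilde f$ on it. Choose a uniformly random horizontal segment $\mathcal L$ across $Q$, and reveal the cells that meet it. Then repeatedly reveal any cell touched by a component of $\{\tilde f=\ell\}$, taken within the revealed cells, that meets $\mathcal L$. On termination all components of $\{\tilde f=\ell\}\cap Q$ meeting $\mathcal L$ are known, and so is $I_\ell(\tilde f)$.

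A block of class $r$ is queried only if $\mathcal L$, or a component of the level set meeting $\mathcal L$, comes within $Cd_r$ of its centre. For $t\ge Cd_r$ this gives
\[ \delta_b\le2t/R+\P\big(\tilde f\in\two_\ell(Cd_r,t)\big). \]
Let $\ell\ne0$. If $r/R<K^{-8}$, take $t=R(r/R)^{1/8}<R/K$. Proposition \ref{p:two}(1) gives $\delta_b\le C(r/R)^{c_0/8}$. If $r/R\ge K^{-8}$, take $t=RK^{-1/8}$. All ranges are at most $RK^{-1/4}$, so Proposition \ref{p:two}(2) gives $\delta_b\le CK^{-c_0/8}$. In either case
\[ \delta_b\le C(r/R)^\kappa. \]

\smallskip
\noindent\textbf{Step 3: the variance.} Put $X=I_\ell(\tilde f)$ and $X'=I_\ell(\bar f)$. A block can be resampled by deleting its old points and adding its new points at independent uniform times in $[0,1]$. The configuration is Poisson at each time, so the Mecke formula yields
\[ \E|X'-X'^{(b)}|\le2\int_b\E|I_\ell(\bar f+ug_y)-I_\ell(\bar f)|\,dm. \]
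By \eqref{e:I} and the symmetry of $\bar f$, for a point of class $r$ the integrand has integral at most $2\Delta(y,r)$ over $\ell\in[-w,w]$. Also $\mathrm{Var}(X)\le\mathrm{Cov}(X,X')+\E|X-X'|$. Using \eqref{e:osss} for the first term, and \eqref{e:trunc} and \eqref{e:I} for the second,
\begin{equation}\label{e:var}
\int_{-w}^0\mathrm{Var}\big(I_\ell(\tilde f)\big)\,d\ell\le C(J+R^{-H}).
\end{equation}

\smallskip
\noindent\textbf{Step 4: from level sets to crossings.} Let $\ell\in[-w,0)$. By Lemma \ref{l:rsw}, $\P(I_\ell(\tilde f)=0)\ge\P(T_Q(\tilde f)\ge0)\ge c$. On the other hand, $I_\ell(\tilde f)=1$ if $T_{Q_0}(\tilde f)\le-w$ and $\{\tilde f\ge0\}$ crosses the square $[5R,6R]\times[0,R]$ from top to bottom. These two events are independent, and the second has probability at least $1/2$. Thus
\begin{equation}\label{e:varlow}
\mathrm{Var}\big(I_\ell(\tilde f)\big)\ge c\,\P(T_{Q_0}(\tilde f)\le-w).
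\end{equation}
Insert this in \eqref{e:var}, and pass from $\tilde f$ to $\bar f$ by \eqref{e:trunc} and Markov's inequality.
\end{proof}

\subsection{Bounding the influences}

\begin{proof}[Proof of Proposition \ref{p:inf}]
\textbf{Step 1: reduction to a saddle point.} Write $T=T_Q(\bar f)$ and $\omega(m)=(r(m)/R)^\kappa(1+|u|)$. For $m\in\eta\cap\mathcal M$, let $\partial_m\tau\ge0$ be the derivative of $\tau(\bar f)$ in the mark of $m$. These finitely many marks have a conditional joint density and $T$ is Lipschitz in them, so $T$ is almost surely differentiable in them. Also $T$ has no atoms. Lemma \ref{l:saddle} provides a probability measure $\pi$ on $\mathcal S$ with
\begin{equation}\label{e:der}
\partial_m\tau=\id_{\{|T|<w\}}\int g_y\,d\pi .
\end{equation}
We have $\Delta(y,r)=\int_{-u_r}^{u_r}\E\,\partial_u\tau(\bar f+ug_y)\,du$ and $\omega(m)\mu(u)\asymp(r(m)/R)^\kappa r(m)^{-2}$. Summing a geometric series in $r$ and using the Mecke formula,
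\begin{equation}\label{e:JV}
J\le C\,\E\sum_{m\in\eta\cap\mathcal M}\omega(m)\,\partial_m\tau=C\,\E\Big[\id_{\{|T|<w\}}\int V\,d\pi\Big],
\end{equation}
where $V(z)=\sum_{m\in\eta\cap\mathcal M}\omega(m)g_y(z)$.

\smallskip
\noindent\textbf{Step 2: the dominant point.} Put $\sigma=\kappa/(8A)$. For $z\in Q$ and each point $m$ contributing to $\bar f$, let
\[ h_m(z)=w^{-1}(r(m)/R)^{\kappa-\sigma}(1+|u|)g_y(z),\qquad h^*(z)=\max_mh_m(z). \]
Let $N_r$ be the largest number of points of class $r$ in $\mathcal M$ that lie in one square of the grid of mesh $r$, and put $N=\sum_r(r/R)^\sigma N_r$. As $N_r$ is a maximum of $C(R/r)^2$ Poisson variables with bounded means,
\begin{equation}\label{e:N}
\|N\|_p\le C_pK^{-\sigma/2}\qquad\text{for every }p.
\end{equation}
At most $CN_r$ points of class $r$ lie within distance $r$ of $z$, and each contributes at most $Cw(r/R)^\sigma h^*(z)$ to $V(z)$. The remaining points of this class contribute at most
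\[ C(r/R)^\kappa r^{-H}N_r\sum_{i\ge0}2^{(2-\alpha)i}\le Cw(r/R)^\sigma N_r. \]
Therefore
\begin{equation}\label{e:V}
V(z)\le CwN\max\{1,h^*(z)\}.
\end{equation}

\smallskip
\noindent\textbf{Step 3: scales inside a core.} Suppose that $h^*(z)=h_m(z)>1$. Let $r$ be the class of $m=(y,u)$, and let $s$ be dyadic with $s\le1+|z-y|<2s$. Set
\[ a=r^{2/\gamma}s^{-\alpha},\qquad\lambda=a/w. \]
Then $(1+|u|)g_y(z)\asymp a$, so $\lambda\ge c_1(R/r)^{\kappa-\sigma}$ for a constant $c_1>0$. Call a dyadic pair $(r,s)$, with $1\le r<R/K$ and $s\ge1$, \emph{relevant} if it satisfies this inequality.

For a relevant pair, $\lambda\ge cK^{\kappa/2}$ is large, and $(r/s)^\alpha=\lambda W(r/R)^H/8$. Using $H\le\kappa/4$ and $W\le(R/r)^{2B_1}$ we obtain successively
\begin{equation}\label{e:scales}
\frac Rr\le C\lambda^{2/\kappa},\qquad\frac rs\ge c\lambda^{1/(2A)},\qquad\frac Rs\le C\lambda^{B_2},\qquad\frac a{Ws^{-H}}=\frac\lambda8\Big(\frac sR\Big)^H\ge c\lambda^{1/2}.
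\end{equation}
The last inequality uses $H<H_0$. By the first, there are $O(i)$ relevant pairs with $2^i\le\lambda<2^{i+1}$. Consequently
\begin{equation}\label{e:sum}
\sum_{(r,s)\text{ relevant}}\lambda^{-1/(2A)}\le CK^{-c}.
\end{equation}
To each relevant pair we attach the large parameter $M=\lambda^{\kappa/(52A)}$.

\smallskip
\noindent\textbf{Step 4: a saddle point in a core needs a partner.} Keep the setting of Step 3, and assume in addition that $z\in\mathcal S$ and $|T|<w$. Suppose that $u>0$; the other case is symmetric. By \eqref{e:scales}, $r$ is large, so $ug_y\ge2c_2a$ on $B(y,10s)$ for a constant $c_2>0$. Define heavy points and the field $\phi$ as in Lemma \ref{l:jump}, for the configuration $\eta-\delta_m$, with $c_2a$ in place of $a$ and with $\bar r=R/K$. The hypotheses of that lemma hold by \eqref{e:scales}.

Let $m'=(y',u')$ be a heavy point of scale less than $R/K$. Then $|u'|\ge c_2r^{2/\gamma}/M$, so $r(m')\ge r/M$. Moreover $|u'|g_{y'}(z)\ge ca/M$. Since $h_{m'}(z)\le h_m(z)$, it follows that $(r(m')/r)^{\kappa-\sigma}\le CM$. Feeding this back into the definition of a heavy point bounds $|y'-y|$. We conclude that
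\begin{equation}\label{e:partner}
r/M\le r(m')\le rM^{2/\kappa},\qquad|y'-y|\le sM^{3/\kappa}.
\end{equation}
By \eqref{e:scales}, $2s\le r$ and $sM^{3/\kappa}\le r$, so both $m$ and $m'$ belong to $\mathcal M$.

Let $\Pi=\Pi(m,s)$ be the set of $m'\in\mathcal M$ that satisfy \eqref{e:partner} and have sign opposite to that of $m$. Suppose that $\eta(\Pi)=0$. Then all the heavy points in question are positive, and so $\bar f\ge ug_y+\phi$. Since $z\in\mathcal S$, a continuum in $\{\bar f\le T\}\cap B(y,10s)$ joins $z$ to $\partial B(y,10s)$. On it,
\[ \phi\le w-2c_2a\le-c_2a. \]
So the event of Lemma \ref{l:jump} occurs; call it $\mathcal B=\mathcal B(m,s)$.

Let $N^m$ be the value of $N$ for $\eta-\delta_m$, so that $N\le N^m+1$, and put
\[ Y(m,s)=(N^m+1)\,\id\{\mathcal B(m,s)\text{ occurs or }N^m>M\}. \]
When $h^*(z)=h_m(z)>1$ we have $wh^*(z)\le C(R/r)^\sigma\omega(m)g_y(z)$, and we have just shown that $N\le2M\eta(\Pi)+Y(m,s)$. Substitute this in \eqref{e:V}, bound the term of the maximiser by a sum over all points, and integrate against $\pi$. By \eqref{e:der} and \eqref{e:JV},
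\begin{equation}\label{e:three}
J\le Cw\,\E N+C\sum_{(r,s)}\Big(\frac Rr\Big)^\sigma\,\E\sum_m\omega(m)\,\partial_m\tau\,\big[Y(m,s)+M\eta(\Pi(m,s))\big].
\end{equation}
Here $(r,s)$ runs over relevant pairs, and $m$ over the points of $\eta\cap\mathcal M$ of class $r$.

\smallskip
\noindent\textbf{Step 5: absorbing the partners.} Fix a relevant pair. Both $Y$ and $\Pi$ depend on the mark of $m$ only through its sign and class.

For the term involving $Y$, apply the Mecke formula and integrate first over $u$. We have $\omega(m)\mu(u)\le Cr^{-2}$, and $\int\partial_u\tau\,du\le2w$. By Lemma \ref{l:jump}, \eqref{e:N} and the Cauchy--Schwarz inequality, $Y$ has expectation at most $C_pM^{-p}$. The contribution to \eqref{e:three} is therefore at most $C_pw(R/r)^{2+\sigma}M^{-p}$. For large $p$ this is at most $Cw\lambda^{-1/(2A)}$.

For the term involving $\Pi$, apply the Mecke formula to both $m$ and $m'$. Let $r^+$ be the largest class not exceeding $rM^{2/\kappa}$. If $u>0>u'$, monotonicity gives
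\begin{align*}
\E\int_0^{u_r}\partial_u\tau(\bar f+u'g_{y'}+ug_y)\,du
&=\E\big[\tau(\bar f+u'g_{y'}+u_rg_y)-\tau(\bar f+u'g_{y'})\big]\\
&\le\E\big[\tau(\bar f+u_rg_y)-\tau(\bar f+u'g_{y'})\big]\\
&\le\Delta(y,r^+)+\Delta(y',r^+).
\end{align*}
The same bound holds with the signs reversed. The right-hand side involves the two points separately. For fixed $y$, the set \eqref{e:partner} has measure at most $C(s/r)^2M^{8/\kappa}$. The same bound holds if we fix $y'$ and integrate over $y$ and $u'$. Also
\[ \omega(m)\mu(u)\le CM^{4/\kappa}(r^+/R)^\kappa(r^+)^{-2}. \]
By \eqref{e:scales}, the contribution to \eqref{e:three} is at most
\[ C(R/r)^\sigma M^{13/\kappa}(s/r)^2J_{r^+}\le C\lambda^{\frac1{4A}+\frac1{4A}-\frac1A}J=C\lambda^{-1/(2A)}J. \]

Summing with \eqref{e:sum}, and using \eqref{e:N} for the first term of \eqref{e:three}, we obtain $J\le CK^{-c}(w+J)$. Since $J<\infty$ and $K$ is large, the proposition follows.
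\end{proof}

\subsection{Restoring the large marks}

\begin{proof}[Proof of Proposition \ref{p:large}]
Call a point \emph{large} if its scale is at least $R/K$. The large points are independent of $\bar f$ and have spatial intensity at most $CK^2R^{-2}$. Put $t_0=RK^{-B_0}\ge1$ and $t_1=RK^{-5}$. With probability at least $1-C/K$:
\begin{enumerate}
\item the balls of radius $t_1$ about the large points within distance $R$ of $Q_0$ are disjoint and avoid $\partial Q_0$;
\item $\bar f$ does not realise the translate of $\two_{-2w}(t_0,t_1)$ about any of these points;
\item $\Sigma:=\sum_{m\text{ large}}|u|(R+|y|)^{-\alpha}\le K^{2A}R^{-H}$.
\end{enumerate}
The first item is a first-moment bound. The second fails with probability at most $CK^2K^{-c_0(B_0-5)}=C/K$, by Proposition \ref{p:two}(1). For the third, take $p\in(2/\alpha,\min\{1,\gamma\})$. Subadditivity gives $\E\Sigma^p\le CK^2R^{-pH}$, and we apply Markov's inequality, noting that $Ap>2$.

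Suppose that (1)--(3) hold and that $T_{Q_0}(\bar f)>-2w$. Take a path crossing $Q_0$ in $\{\bar f>-2w\}$. By (2), each large point of $Q_0$ is surrounded, between the radii $t_0$ and $t_1$, by a circuit on which $\bar f+2w$ has a constant strict sign. If the sign is negative, the path stays outside the circuit. If it is positive, reroute the path along the circuit. We obtain a crossing in $\{\bar f>-2w\}$ at distance at least $t_0$ from all large points. Along it,
\[ |f-\bar f|\le CK^{AB_0}\Sigma\le CK^{B_1}R^{-H}. \qedhere \]
\end{proof}

\section{The correlation length}\label{s:main}

\begin{proof}[Proof of Theorem \ref{t:main}]
\textbf{The lower bound in \eqref{e:main}.} The threshold of $[0,\rho R]\times[0,R]$ is at most $0$ with probability at least $1/2$. Apply Lemma \ref{l:add} to the set $E(\rho R,\ell+R^{-H})$ with the signs of its marks reversed, and use \eqref{e:E}.

\smallskip
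\noindent\textbf{The upper bound in \eqref{e:main}.} First let $\rho=3$. We may assume that $t=\ell R^H$ is large. Take $W$ from Theorem \ref{t:window}, and apply Lemma \ref{l:jump} with
\[ y=0,\qquad s=R,\qquad a=\ell/2,\qquad M=t^{1/3},\qquad\bar r=\infty. \]
The heavy points have total measure at most $C(M/t)^\gamma$, so there are two or more of them with probability at most $Ct^{-4\gamma/3}$. For a fixed small $c_3>0$, a point with $|u|(R+|y|)^{-\alpha}>c_3\ell$ is present with probability at most $Ct^{-\gamma}$.

Exclude both events and suppose that $T_R<-\ell$. A top--bottom continuum in $\{f\le-\ell\}$ contains a subcontinuum of diameter at least $R/4$ that stays at distance at least $R/4$ from the heavy point, if there is one. On it that point contributes at most $Cc_3\ell\le\ell/2$ in absolute value. So the event of Lemma \ref{l:jump} occurs, and this has probability at most $Ct^{-\gamma}$.

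Gluing $O(\rho)$ horizontal and vertical crossings now gives, with $C$ independent of $\rho\ge1$,
\begin{equation}\label{e:long}
1-\P(\cross_\ell(\rho R,R))\le C\rho\,(1+\ell R^H)^{-\gamma}.
\end{equation}

\smallskip
\noindent\textbf{The correlation length.} The bound $\xi(\ell)\le C\ell^{-1/H}$ is immediate from \eqref{e:long}. For the reverse bound let $T=T_{[0,R]^2}(f)$, so that $\P(T\ge0)=1/2$. Given $\delta>0$ and $R\ge1$ with $\delta R^{2/\gamma}\ge1$, the set
\[ \{2R\le|y|\le3R,\ |u|\ge\delta R^{2/\gamma}\} \]
has measure at least $c\delta^{-\gamma}$. If it contains points of $\eta$, condition on everything except the mark of the one nearest the origin. This mark has conditional density at most $C/(\delta R^{2/\gamma})$, and $T$ increases in it at rate at least $cR^{-\alpha}$. Hence
\[ \P(-\ell\le T<0)\le e^{-c\delta^{-\gamma}}+C\ell R^H/\delta. \]
Choose $\delta$ small, and then $R=c\ell^{-1/H}$ with $c$ small. For small $\ell$ the right-hand side is less than $1/2-\eps$, so $\xi(\ell)\ge R$.
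\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
(1) For $\ell\le0$ use Proposition \ref{p:one}. For $\ell>0$ the bound \eqref{e:long} is summable over $R=2^k$. By the Borel--Cantelli lemma, on every large dyadic scale $\{f+\ell\ge0\}$ contains a circuit around the origin and a path joining it to the circuit on the next scale. Their union is unbounded and connected, and it meets every unbounded component.

(2) The upper bound is Proposition \ref{p:one} with $s=1$ and $S=\ell^{-1/H}$. For the lower bound, note that $\theta(1)>0$ by (1), continuity and stationarity. Lemma \ref{l:add} with $E(R,1)$ shows that $\{f\ge0\}$ connects $0$ to $\partial B(R)$ with probability at least $cR^{-\gamma H}$. Take $R=C\ell^{-1/H}$ with $C$ large. By \eqref{e:long}, the circuits and paths used in (1) exist on all scales above $R/100$ with probability at least $1/2$. Positive association gives $\theta(\ell)\ge cR^{-\gamma H}\ge c'\ell^\gamma$.

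(3) By \eqref{e:long}, $\P(\cross_\ell(\rho R,R))\ge1/2$ for $\ell=C\rho^{1/\gamma}R^{-H}$ with $C$ large. Apply Lemma \ref{l:add} with $E(\rho R,\ell)$, whose measure is comparable to $\rho^{-1-\gamma H}$.
\end{proof}

\section{Gaussian fields}\label{s:gauss}

We now prove Theorem \ref{t:gauss}. The argument is shorter because there are no cores. Put $H=a/2\le1/4$. In this section `uniform' means depending only on $q$. Let $F_S$ be the part of \eqref{e:F} with $t\le S$. It is positively associated by Pitt's theorem \cite{Pitt}, so Lemma \ref{l:rsw} applies to it.

\smallskip
We need two facts. First, let $\phi$ be generated by any deterministic part of the noise with $t\ge t_0$, and let $D\subset B(10s)$ be a square with $s\le Ct_0$. Applying the Sobolev embedding as in Appendix \ref{s:app} gives
\begin{equation}\label{e:gosc}
\E\sup_D|\phi-\phi(0)|^2\le C(s/t_0)^2t_0^{-2H},\qquad\E\sup_D|\phi|^2\le CH^{-1}t_0^{-2H},
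\end{equation}
with $C$ uniform. Second, for $s\ge1$, shift $\mathcal W$ by the function $s^{-3/2}\id\{s\le t\le2s,\ |y|\le20s\}$. This function has bounded $L^2$ norm, and the shift raises the field by at least $cs^{-H}$ on $B(10s)$, with $c$ uniform. We call it the \emph{standard shift} on scale $s$.

\begin{lemma}\label{l:gtwo}
There are uniform $c_0\in(0,1)$ and $C_0$ such that $\P(F_{S'}\in\two_\ell(s,S))\le C_0(s/S)^{c_0}$ for all $\ell\in\R$ and $1\le s\le S\le S'$.
\end{lemma}
\begin{proof}
Follow the proof of Proposition \ref{p:two}(1), defining the shells by $\max\{|y|,t\}$ in place of $|y|$. It suffices to check \eqref{e:build} and \eqref{e:spoil}.

Shells with $j<k$ do not affect $\mathcal A(0,s_k)$. For $j=k+i$, only noise with $t\ge s_kM^{2i-1}/2$ affects $[-3s_k,3s_k]^2$. So \eqref{e:gosc} and Chebyshev's inequality give \eqref{e:spoil} with $\gamma=2$.

Write $\phi_k=\phi'+\phi''$, where $\phi'$ is the part with $t\le s_k/2$. On the annulus $\phi'$ equals $F_{s_k/2}$, so its barrier is non-negative with probability bounded below. The field $\phi''$ is independent of $\phi'$. By \eqref{e:gosc} and symmetry, it is at least $-Ls_k^{-H}$ on the annulus with probability at least $1/4$, for a uniform $L$. A bounded multiple of the standard shift on scale $s_k$ is supported in the $k$-th shell and raises the field by $(L+3)s_k^{-H}$. The Cameron--Martin theorem now gives \eqref{e:build}.
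\end{proof}

\begin{proof}[Proof of Theorem \ref{t:gauss}]
Take $a_0=\min\{c_0,1/2\}$, so that $H<c_0/2$. Let $R\ge4$, let $Q_0$ and $Q$ be as in Section \ref{s:window}, and put $\tilde F=F_{R/2}$. By \eqref{e:gosc},
\[ \E\sup_Q|F-\tilde F|\le CR^{-H}. \]
Divide the noise affecting $\tilde F$ on $Q$ into finitely many blocks, in each of which $t\in[r,2r)$ for a dyadic $r$, and $y$ lies in a square of side $r$. Determine $I_\ell(\tilde F)$ by the algorithm of Proposition \ref{p:osss}. Lemma \ref{l:gtwo}, used between the radii $Cr$ and $\sqrt{rR}/2$, gives $\delta_b\le C(r/R)^{c_0/2}$.

Write $T=T_Q(\tilde F)$. We claim that, for each $r$,
\begin{equation}\label{e:ginf}
\sum_{b\text{ of scale }r}\E|T-T^{(b)}|\le Cr^{-H}.
\end{equation}
Expand the noise in each block in an orthonormal basis. The partial sums of the field converge uniformly on $Q$, in mean, so it suffices to prove \eqref{e:ginf} for finitely many coefficients, with a constant independent of their number. Interpolating by a rotation between a block and its independent copy gives the Maurey--Pisier bound $\E|T-T^{(b)}|\le C\,\E|\nabla_bT|$. The kernel in \eqref{e:F} at a point $z$, restricted to $b$, has $L^2$ norm at most $Cr^{-H}$. It vanishes unless $z$ is within distance $2r$ of the square of $b$. By Lemma \ref{l:saddle} and Bessel's inequality, $|\nabla_bT|$ is at most $Cr^{-H}$ times the $\pi$-measure of this neighbourhood. These neighbourhoods have bounded overlap, which proves \eqref{e:ginf}.

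Apply \eqref{e:osss} with $X=X'=I_\ell(\tilde F)$, and integrate over $\ell$ using \eqref{e:I}. We obtain
\[ \int_\R\mathrm{Var}\big(I_\ell(\tilde F)\big)\,d\ell\le C\sum_{r\le R}(r/R)^{c_0/2}r^{-H}\le CR^{-H}. \]
The proof of \eqref{e:varlow} applies unchanged, for any $w>0$. Hence
\[ \P(T_{Q_0}(F)\le-2w)\le\frac{C}{wR^H}, \]
and so $\xi(\ell)\le C\ell^{-1/H}$.

Conversely, a multiple $C\ell R^H$ of the standard shift on scale $R$ raises $F$ by at least $\ell$ on $[0,R]^2$. It changes the law of the noise by at most $C\ell R^H$ in total variation. This shows that $T_{[0,R]^2}(F)$ has no atoms, and that $\P(\cross_\ell(R,R))\le1/2+C\ell R^H$. Therefore $\xi(\ell)\ge c\ell^{-1/H}$.
\end{proof}

\appendix
\section{Concentration inequalities}\label{s:app}

For $v>0$ we have $\int\min\{1,|u|/v\}^2\mu(u)\,du\le Cv^{-\gamma}$, with $C$ uniform because $2/A<\gamma<8/7$. So, for every measurable $h\ge0$ on $\R^2$ and every $t>0$,
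\begin{equation}\label{e:int}
\int\min\{t,|u|h(y)\}^2\,dm\le Ct^{2-\gamma}\int h^\gamma .
\end{equation}

\begin{lemma}\label{l:conc}
Let $D$ be a square of side $s>0$. Let $\psi_m\in C^2(D)$ depend measurably on $m=(y,u)$ and be odd in $u$. Suppose that $s^{|k|}\sup_D|\partial^k\psi_m|\le b(m)$ for $|k|\le2$, where $b$ is even in $u$, and that $\sum_{m\in\eta}\psi_m$ converges absolutely in $C^2(D)$. Put $X=\sup_D|\sum_{m\in\eta}\psi_m|$. Then, for $p\ge2$,
\begin{equation}\label{e:mom}
\|X\|_2\le C\|b\|_2,\qquad\|X\|_p\le C_p\big(\|b\|_2+\|b\|_\infty\big).
\end{equation}
If $b(m)=|u|h(y)$, then for every $t>0$,
\begin{equation}\label{e:tail}
\P(X>t)\le Ct^{-\gamma}\int h^\gamma .
\end{equation}
The constants $C$ are uniform, and $C_p$ depends only on $p$.
\end{lemma}

\begin{proof}
Rescale $D$ to the unit square. By the Sobolev embedding, $X$ is at most a constant times the $W^{2,2}(D)$ norm of the sum. At each point of $D$, each derivative of order at most two is a Poisson integral, centred by oddness. Its second moment is at most $\|b\|_2^2$. By Rosenthal's inequality its $L^p$ norm is at most $C_p(\|b\|_2+\|b\|_p)\le2C_p(\|b\|_2+\|b\|_\infty)$. Minkowski's inequality gives \eqref{e:mom}.

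For \eqref{e:tail}, a point with $b(m)>t$ is present with probability at most $|\{b>t\}|$. Apply \eqref{e:mom} and Chebyshev's inequality to the sum over the other points. The total is at most $Ct^{-2}\int\min\{t,b\}^2\,dm$, and \eqref{e:int} completes the proof.
\end{proof}

\end{document}
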